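\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\dr}{\mathfrak d}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\sgn}{sgn}

\title{On the Hubbard chain's ground-state energy and Mott gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Lieb--Wu solution for the ground state of the one-dimensional Hubbard model at every coupling, density and magnetisation, by establishing the existence and the condensation of the nested Bethe roots. It follows that the half-filled chain is a Mott insulator for every $U>0$: the charge gap converges to the positive value predicted in 1968, and one-particle correlations decay exponentially. We also show that the compressibility is positive and finite at all other densities, derive the finite-size corrections of a two-component Luttinger liquid, and prove that the attractive chain has a spin gap at every coupling. The main tool is a self-improving one-sided bound on the counting function of the six-vertex model at $\Delta=-1$, which forms the inner level of the Bethe Ansatz.
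\end{abstract}

\section{Introduction}

\subsection{Definition of the model}

The Hubbard model is the basic model of interacting electrons in a solid. In 1968, Lieb and Wu \cite{LW68} applied the nested Bethe Ansatz of Gaudin and Yang to its one-dimensional version. They concluded that the half-filled chain is an insulator for every repulsion $U>0$, however weak. Like Lieb's computation for the six-vertex model, their argument assumes that certain Bethe roots exist, describe the ground state, and condense. For the six-vertex model these assumptions are now theorems, see Kozlowski \cite{Koz18} and Duminil-Copin, Kozlowski, Krachun, Manolescu and Tikhonovskaia \cite{DKKMT}. We prove them here for the Hubbard chain, with enough precision to resolve the addition of a single electron. We refer to \cite{book} for background.

Let $L$ be even, and let $c_{z,a}$ be fermionic annihilation operators, with $z\in\mathbb Z/L\mathbb Z$ and $a\in\{\uparrow,\downarrow\}$. The Hamiltonian is
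\[
H:=-\sum_{z,a}\big(c^*_{z,a}c_{z+1,a}+c^*_{z+1,a}c_{z,a}\big)+U\sum_z c^*_{z,\uparrow}c_{z,\uparrow}c^*_{z,\downarrow}c_{z,\downarrow}.
\]
Write $E(N,M)=E_U(N,M)$ for its lowest eigenvalue in the sector of $N$ electrons, $M$ of which have spin down, and set $S:=N/2-M$. By $SU(2)$ invariance, the lowest energy of $N$ electrons is $E(N):=E(N,\lfloor N/2\rfloor)$. The substitution $c_{z,a}\mapsto(-1)^zc^*_{z,a}$, made for the up spins or for both species, gives
\begin{equation}\label{sym}
E_{-U}(N,M)=E_U(L-N+2M,M)-UM,\qquad E(2L-N)=E(N)+U(L-N).
\end{equation}
These substitutions and spin reversal reduce every case to $U>0$, $N\le L$ and $M\le N/2$, which we assume unless stated otherwise.

Let $\widetilde H$ be obtained from $H$ by multiplying the hopping of spin $a$ between $L$ and $1$ by $(-1)^{N_a-1}$, where $N_\uparrow=N-M$ and $N_\downarrow=M$. Write $\widetilde E(N,M)$ for its lowest eigenvalue. In the occupation basis, ordered first by spin and then by position, $\widetilde H$ is irreducible with non-positive off-diagonal entries. The Perron--Frobenius theorem therefore applies to it. We have $\widetilde H=H$ when $N_\uparrow$ and $N_\downarrow$ are odd, and in general\footnote{Both matrices are real. Apply $\exp(i\pi L^{-1}\sum_zz\,c^*_{z,a}c_{z,a})$, for each species $a$ whose boundary sign differs, to a real ground state of one of them. This gives a trial state for the other, in which the kinetic energy of that species, at most $2L$ in modulus, is multiplied by $\cos(\pi/L)$.}
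\begin{equation}\label{twist}
|E(N,M)-\widetilde E(N,M)|\le 2\pi^2/L .
\end{equation}

\subsection{Main results}

Set
\[
t:=\frac2U,\qquad \xi(x):=\frac{2}{\pi(1+4x^2)},\qquad K(x):=\frac1{\pi(1+x^2)}.
\]
The \emph{Lieb--Wu equations}, with unknowns $Q\in(0,\pi]$, $B\in(0,\infty]$, $\rho$ and $\sigma$, read
\begin{equation}\label{LW}
\begin{aligned}
\rho(k)&=\frac1{2\pi}+t\cos k\int_{-B}^B\xi(t\sin k-\lambda)\sigma(\lambda)d\lambda,&\quad\int_{-Q}^Q\rho&=n,\\
\sigma(\lambda)&=\int_{-Q}^Q\xi(\lambda-t\sin k)\rho(k)dk-\int_{-B}^BK(\lambda-\lambda')\sigma(\lambda')d\lambda',&\int_{-B}^B\sigma&=m.
\end{aligned}
\end{equation}

\begin{theorem}\label{t:energy}
Let $U>0$, $0<n\le1$ and $0<m\le n/2$. The system \eqref{LW} has exactly one solution for which $\rho$ and $\sigma$ are even and positive on $[-\pi,\pi]$ and $\R$, respectively. If $N/L\to n$ and $M/L\to m$, then
\[
\frac{E(N,M)}L\longrightarrow e(n,m):=-2\int_{-Q}^Q\cos k\,\rho(k)dk .
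\]
\end{theorem}

The case $(n,m)=(1,\frac12)$ is due to Goldbaum \cite{Gol05}. The next theorem is the central claim of \cite{LW68}. Define
\[
\Gamma(U):=\frac{16}U\int_1^\infty\frac{\sqrt{y^2-1}}{\sinh(2\pi y/U)}dy>0 .
\]

\begin{theorem}\label{t:gap}
For every $U>0$,
\[
E(L+1)+E(L-1)-2E(L)=\Gamma(U)+O(1/L).
\]
Moreover, there are $c,C>0$ depending only on $U$ such that every normalised ground state $\Psi$ with $N=L$ satisfies $|\langle\Psi,c^*_{z,a}c_{z',a}\Psi\rangle|\le Ce^{-c\,\mathrm{dist}(z,z')}$.
\end{theorem}

This form of the Lieb--Wu gap is due to Ovchinnikov \cite{Ovc70}. As $U\to0$ one has $\Gamma(U)\sim\frac8\pi\sqrt U e^{-2\pi/U}$, so the gap is invisible in perturbation theory. We know of no earlier proof that it is positive for small $U$.

Half filling is the only insulating density. Put $e(n):=e(n,n/2)$, and extend $e$ to $(1,2)$ by \eqref{sym}.

\begin{theorem}\label{t:metal}
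For every $U>0$, the function $e$ is real-analytic on $(0,1]$, and $e''>0$ on $(0,1)$. There exists $C(U)>0$ such that, as $\delta\searrow0$,
\[
e(1-\delta)=e(1)-\tfrac12(U-\Gamma(U))\,\delta+C(U)\delta^3+O(\delta^4).
\]
\end{theorem}

Thus the chemical potential $e'$ has exactly one jump in $(0,2)$, of size $\Gamma(U)$. The doping grows like the square root of the distance to this plateau.

The next result exhibits separate charge and spin modes, each with central charge one. It was predicted in \cite{WE87,Woy89,FK90}. The velocities $v_c$ and $v_s$ are given in \eqref{vel}. Both are positive for $n<1$. At $n=1$, one has $v_c=0$ and $v_s=2I_1(2\pi/U)/I_0(2\pi/U)$, where $I_0,I_1$ are modified Bessel functions.

\begin{theorem}\label{t:cft}
Let $U>0$. If $N/L\to n\in(0,1]$ with $S$ fixed, then
\[
\widetilde E(N,M)=L\,e(N/L)-\frac{\pi(v_c+v_s)}{6L}+\frac{\pi v_sS^2}{L}+o(1/L).
\]
\end{theorem}

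Finally, an arbitrarily weak attraction binds the electrons into singlets, as predicted in \cite{BW86}.

\begin{theorem}\label{t:attr}
Let $U>0$ and $2p/L\to d\in(0,1)$. Then $E_{-U}(2p,p-1)-E_{-U}(2p,p)$ converges to the limit \eqref{spingap}, which is larger than $\Gamma(U)$.
\end{theorem}

For $2p=L$ the limit is $\Gamma(U)$, by \eqref{sym} and Theorems \ref{t:metal} and \ref{t:cft}. Densities $d>1$ follow by particle--hole symmetry.

\subsection{The nested Bethe Ansatz}

Let $\Theta_1(x):=\frac1\pi\arctan2x$ and $\Theta_2(x):=\frac1\pi\arctan x$, so that $\Theta_1'=\xi$ and $\Theta_2'=K$. Given real numbers $k_1,\dots,k_N$ and $\lambda_1,\dots,\lambda_M$, put $x_j:=t\sin k_j$ and define the \emph{counting functions}
\[
Z_c(k):=\frac{Lk}{2\pi}+\sum_\alpha\Theta_1(t\sin k-\lambda_\alpha),\qquad
Z_s(\lambda):=\sum_j\Theta_1(\lambda-x_j)-\sum_\alpha\Theta_2(\lambda-\lambda_\alpha).
\]
The method has four steps.

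\paragraph{Step 1} Solve the \emph{Bethe equations}
\begin{equation}\label{BE}
Z_c(k_j)=j-\tfrac{N+1}2,\qquad Z_s(\lambda_\alpha)=\alpha-\tfrac{M+1}2\qquad(1\le j\le N,\ 1\le\alpha\le M).
\end{equation}

\paragraph{Step 2} Consider electrons at $z_1\le\dots\le z_N$, of which those numbered $y_1<\dots<y_M$ have spin down. Give the corresponding ordered product of creation operators the coefficient
\begin{equation}\label{vec}
\begin{aligned}
\psi(z,y):=\sum_{P\in\mathfrak S_N}&\sgn(P)\,e^{i\sum_jk_{Pj}z_j}\sum_{P'\in\mathfrak S_M}\prod_{\alpha<\beta}\frac{\lambda_{P'\alpha}-\lambda_{P'\beta}-i}{\lambda_{P'\alpha}-\lambda_{P'\beta}}\\
&\times\prod_\alpha\Big(\frac1{\lambda_{P'\alpha}-x_{Py_\alpha}+\frac i2}\prod_{j<y_\alpha}\frac{\lambda_{P'\alpha}-x_{Pj}-\frac i2}{\lambda_{P'\alpha}-x_{Pj}+\frac i2}\Big).
\end{aligned}
\end{equation}
If \eqref{BE} holds and $t>0$, the resulting vector, which may be zero, satisfies
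\begin{equation}\label{eig}
\widetilde H\psi=\Big(-2\sum_j\cos k_j\Big)\psi .
\end{equation}
This is the algebraic content of \cite{LW68}, which we take as known. A full derivation is in \cite[Chapter 3]{book}, and the version with boundary twists is in \cite{SS90}. The signs in $\widetilde H$ are those for which the symmetric quantum numbers in \eqref{BE} are admissible.

\paragraph{Step 3} Show that $-2\sum_j\cos k_j$ is the lowest eigenvalue.

\paragraph{Step 4} Expand this sum as $L\to\infty$.

\medskip
Lieb and Wu returned to the problem in \cite{LW03}, where they studied the integral equations rigorously and set out the assumptions that remained. Goldbaum \cite{Gol05} treated Steps 1 and 3 for odd $N_\uparrow,N_\downarrow$ by a topological continuation from $U=\infty$. He carried out Step 4 to leading order for the half-filled absolute ground state. We do not use these results. For small $U>0$ and away from half filling, Luttinger liquid behaviour was established by renormalisation in \cite{BFM14}.

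Step 4 presents two difficulties. First, $k\mapsto\sin k$ is not monotone, and for small $U$ the density $\rho(\pi)$ can be exponentially small. Second, the equations for $\pmb\lambda$ are those of an inhomogeneous six-vertex model at $\Delta=-1$, and zero magnetisation corresponds to a density $1/2$ of up arrows. This is where the estimates of \cite{DKKMT} degenerate: there, Theorem 6 requires $S\ge C(\log N)^2$, and its error on a sum over the roots is $O(\log N)$. Theorem \ref{t:gap} requires $S\le\frac12$ and an error $o(1)$.

\subsection{Results for Bethe's equations}

A solution of \eqref{BE} is \emph{ordered} if both sequences are strictly increasing. It is \emph{symmetric} if $k_{N+1-j}=-k_j$ and $\lambda_{M+1-\alpha}=-\lambda_\alpha$. For such a solution, set
\[
F(\lambda):=\tfrac12\sum_\alpha\sgn(\lambda-\lambda_\alpha),\qquad \eta:=Z_s-F,\qquad \dr:=\sup_{x<y}\big(\eta(x)-\eta(y)\big).
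\]
The function $\eta$ is odd, tends to $\pm S$ at $\pm\infty$, and jumps from $\frac12$ to $-\frac12$ at every root. It is large when $S$ is large, but its \emph{drop} $\dr$ is not. Our method rests on the fact that the bound $\dr\le1.1$ implies the bound $\dr\le1$.

\begin{theorem}[Existence of condensed solutions]\label{t:roots}
For every $t_0>0$ there are $L_0$ and $c_0>0$ with the following property. If $L\ge L_0$ and $2\le2M\le N\le L$, then \eqref{BE} has an ordered symmetric solution, analytic in $t\in[0,t_0]$, such that
\begin{enumerate}
\item[\rm(i)] $Z_c'\ge c_0L$ on $\R$, and $\dr\le1$;
\item[\rm(ii)] $Z_s'(\lambda)\asymp Ne^{-\pi|\lambda|}$ and $Z_s''=O(Z_s')$ on $[\lambda_1,\lambda_M]$, and $Ne^{-\pi\lambda_M}\asymp S+1$.
\end{enumerate}
The implicit constants depend only on $t_0$.
\end{theorem}

\begin{theorem}[The Bethe Ansatz gives the ground-state energy]\label{t:PF}
For this solution and $t\in(0,t_0]$, one has $\widetilde E(N,M)=-2\sum_j\cos k_j$.
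\end{theorem}

Several ideas are borrowed. The passage to the resolvent kernel, and the use of analytic continuation together with the Perron--Frobenius theorem, come from Yang and Yang \cite{YY66} and from \cite{DKKMT}. Dressed energies are used as in \cite{Woy89,FK90}. Lemma \ref{l:spin} is a version on the real line of the dilogarithm computation of \cite{KBP91,DdV95}.

\paragraph{Organization}
Sections \ref{s:roots} and \ref{s:PF} deal with the Bethe equations. Sections \ref{s:energy} to \ref{s:attr} prove Theorems \ref{t:energy}, \ref{t:metal}, \ref{t:cft}, \ref{t:gap} and \ref{t:attr}, in that order. The kernels $s$, $\Theta_0$ and $R$ are defined in Appendix \ref{A}, and Appendix \ref{B} contains the explicit computations at half filling. Constants may depend on $t_0$, but never on $L$, $N$ or $M$.

\section{Proof of Theorem \ref{t:roots}}\label{s:roots}

We continue the solution along a path with two legs. On the first leg $t=0$, and $\Theta_1,\Theta_2$ are replaced by their six-vertex analogues at $\Delta=-\cos\gamma$ (see Appendix \ref{A}), with $\gamma$ decreasing from $\pi/2$ to $0$. On the second leg $\gamma=0$, and $t$ increases from $0$ to $t_0$. All solutions below are ordered and symmetric. In particular, $Z_c(k)=Lk/2\pi$ on the first leg.

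Sums over roots are compared with integrals by the midpoint rule.

\begin{lemma}\label{l:mid}
Let $Z$ be increasing on $[u,v]$, with $Z(v)-Z(u)\in\mathbb N$. Let $u_j\in[u,v]$ be the points at which $Z-Z(u)\in\mathbb Z+\frac12$. Then
\[
\Big|\sum_j\varphi(u_j)-\int_u^v\varphi\,dZ\Big|\le\tfrac12\int_u^v|\varphi'| .
\]
Suppose moreover that $v-u=O(1)$, that $Z'\ge cL$, and that $Z/L$ and $\varphi$ have three bounded derivatives. Then
\[
\sum_j\varphi(u_j)-\int_u^v\varphi\,dZ=-\frac1{24}\Big[\frac{\varphi'}{Z'}\Big]_u^v+O(L^{-2}).
\]
\end{lemma}

\begin{proof}
Apply the Euler--Maclaurin formula to $\varphi\circ Z^{-1}$. In the second case, the third derivative of this function is $O(L^{-3})$, on an interval of length $O(L)$.
\end{proof}

All derivatives of $Z_c$ and $Z_s$ are $O(L)$. Moreover $Z_c$ is odd, and $Z_c(k+2\pi)=Z_c(k)+L$. When $Z_c$ is increasing, the lemma therefore applies to $k_1,\dots,k_N$ on $[-Q_L,Q_L]$, where
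\[
Q_L:=Z_c^{-1}(N/2)\le\pi .
\]
It also applies over a full period, once we add the \emph{holes} $k_j:=Z_c^{-1}(j-\frac{N+1}2)$, $N<j\le L$. Since $Z_c'-L/2\pi$ equals $\cos k$ times a function of $\sin k$, we have for every $f$
\begin{equation}\label{period}
\int_{-\pi}^\pi f(t\sin k)\,dZ_c(k)=\frac L{2\pi}\int_{-\pi}^\pi f(t\sin k)\,dk .
\end{equation}

\subsection{A self-improving estimate}

Let $\nu:=\sum_{j\le N}\delta_{x_j}$. By definition $Z_s=\Theta_1*\nu-K*F$. Substituting $F=Z_s-\eta$ and inverting $1+K$ gives
\begin{equation}\label{Zs}
Z_s=\Theta_0*\nu+R*\eta .
\end{equation}
On the second leg, we convolve $F=\Theta_0*\nu-(\eta-R*\eta)$ with $\xi$ and use \eqref{conv}. This gives
\begin{equation}\label{Zc}
Z_c'(k)=\frac L{2\pi}+t\cos k\;g(t\sin k),\qquad 0\le g:=\sum_\alpha\xi(\cdot-\lambda_\alpha)=R*\nu-(s*\eta)'.
\end{equation}
If $G$ is even, integrable and non-increasing on $\R_+$, then
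\begin{equation}\label{one}
(G*\eta)'(x)=\int_0^\infty|G'(y)|\big(\eta(x+y)-\eta(x-y)\big)dy\ge-\dr\,G(0).
\end{equation}
Since $R\ge0$ has mass at most $\frac12$ and $\eta$ is odd, we also have
\begin{equation}\label{two}
R*\eta(x)-R*\eta(y)\le\dr/2\quad(x<y),\qquad R*\eta(x)\ge-\dr/4\quad(x\ge0).
\end{equation}
Let $\rho_\pi$ be the half-filled density \eqref{rhopi}. By Lemma \ref{l:half} and continuity,
\[
c_0:=\tfrac12\min\{\rho_\pi(k):k\in\R,\ 0\le t\le t_0\}\in(0,\tfrac1{4\pi}].
\]

\begin{proposition}\label{p:boot}
Let $L$ be large, and consider a solution at any point of the path with $\dr\le1.1$ and $Z_c'\ge c_0L/2$. Then {\rm(i)} holds, $Z_s'(\lambda_\alpha)>0$ for every $\alpha$, and $\lambda_M=O(\log L)$. On the second leg, {\rm(ii)} holds as well.
\end{proposition}

\begin{proof}
\emph{Location of the roots.} The function $\tau:=N/4-\Theta_0*\nu$ decreases to $0$. By \eqref{Zs},
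\begin{equation}\label{out}
\eta=S/2-\tau+R*\eta\qquad\text{on }(\lambda_M,\infty).
\end{equation}
Evaluating at $\lambda_M$ and using \eqref{two}, we get
\begin{equation}\label{last}
\tau(\lambda_M)=\tfrac{S+1}2+R*\eta(\lambda_M)\ge\tfrac12-0.275>\tfrac15 .
\end{equation}
All the roots therefore lie in the interval $J:=\{\lambda:\tau(|\lambda|)\ge\frac15\}$, whose length is $O(\log L)$.

\emph{Monotonicity of $Z_s$ on $J$.} We claim that $s*\nu\ge\frac25$ on $J$. Let $\lambda\in J$ be non-negative. If $\lambda\ge\max_jx_j$, then $s*\nu(\lambda)\ge2\tau(\lambda)\ge\frac25$ by \eqref{sq}. Otherwise, recall that the sequence $(x_j)$ is symmetric and has increments at most $2t_0/(c_0L)$. Some $x_j$ is thus within $\frac15$ of $\lambda$, and $s(\frac15)>\frac25$. This proves the claim. By \eqref{Zs}, \eqref{one} and $R(0)<0.221$,
\begin{equation}\label{low}
Z_s'\ge s*\nu-\tfrac14\quad\text{on }\R,\qquad\text{hence}\qquad Z_s'\ge\tfrac13\,s*\nu\quad\text{on }J .
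\end{equation}

\emph{The drop.} By \eqref{low}, $\eta\ge-\frac12$ on $J\cap(\lambda_1,\infty)$. To the right of $J$, \eqref{out} gives $\eta\ge-0.2-0.275>-\frac12$. So $\eta\ge-\frac12$ on $(\lambda_1,\infty)$, and by symmetry $\eta\le\frac12$ on $(-\infty,\lambda_M)$. If there is a root between $x<y$, it follows that $\eta(x)-\eta(y)\le1$. If there is none, then $\eta(x)-\eta(y)=Z_s(x)-Z_s(y)\le0.55$ by \eqref{Zs} and \eqref{two}. Hence $\dr\le1$.

\emph{Monotonicity of $Z_c$.} Only the second leg needs an argument. If $\cos k\ge0$, then $Z_c'(k)\ge L/2\pi$. For the other values of $k$ we need an upper bound on $g$. By \eqref{one}, $g\le R*\nu+\frac12$. Since $R\ge0$, adding the holes can only increase $R*\nu$. Lemma \ref{l:mid} and \eqref{period} then give
\[
g(x)\le\frac L{2\pi}\int_{-\pi}^\pi R(x-t\sin k')dk'+C .
\]
Therefore $Z_c'(k)\ge L\rho_\pi(k)-Ct_0\ge c_0L$ when $\cos k<0$ and $L$ is large.

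\emph{Proof of {\rm(ii)}.} Since $\dr\le1$ and $\eta(\pm\infty)=\pm S$, we have $|\eta|\le S+1$. Then \eqref{last} and \eqref{two} give $\frac14(S+1)\le\tau(\lambda_M)\le S+1$. As $|x_j|\le t_0$, both $s*\nu(\lambda)$ and $\tau(|\lambda|)$ are of order $Ne^{-\pi|\lambda|}$, and $(s*\nu)'=O(s*\nu)$. It follows that $Ne^{-\pi\lambda_M}\asymp S+1$. The first two derivatives of $R*\eta$ are $O(S+1)$, hence $O(Ne^{-\pi|\lambda|})$ on $[\lambda_1,\lambda_M]$. We conclude by \eqref{Zs} and \eqref{low}.
\end{proof}

\subsection{Invertibility of the differential}

\begin{proposition}\label{p:inv}
For $L$ large, the differential of \eqref{BE} in $(\pmb k,\pmb\lambda)$ is invertible at every solution as in Proposition \ref{p:boot}.
\end{proposition}

\begin{proof}
On the first leg the differential is block triangular. Its diagonal blocks are $\frac L{2\pi}\mathrm{Id}$ and
\begin{equation}\label{gaudin}
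\big(Z_s'(\lambda_\alpha)\delta_{\alpha\beta}+K(\lambda_\alpha-\lambda_\beta)\big)_{\alpha,\beta}.
\end{equation}
The latter is positive definite because $\widehat K\ge0$.

On the second leg, let $(\pmb u,\pmb v)$ be in the kernel, and put $f:=\sum_\alpha v_\alpha\,\xi(\cdot-\lambda_\alpha)$. The first group of equations gives $Z_c'(k_j)u_j=f(x_j)$. Insert this in the second group, multiply by $v_\alpha$ and sum over $\alpha$. Since $K=\xi*\xi$, we obtain
\[
A+\int_\R f^2=\sum_{j\le N}\frac{t\cos k_j\,f(x_j)^2}{Z_c'(k_j)},\qquad\text{where }A:=\sum_\alpha Z_s'(\lambda_\alpha)v_\alpha^2 .
\]
By Lemma \ref{l:mid}, the right-hand side is at most
\[
\int_{-t\sin Q_L}^{t\sin Q_L}f^2+\frac CL\sup(f^2+f'^2).
\]
By (ii), a unit interval containing $\lambda_\alpha$ contains $O(Z_s'(\lambda_\alpha))$ roots. Hence $\sum_\alpha\xi(x-\lambda_\alpha)^2/Z_s'(\lambda_\alpha)\le C$. As $|\xi'|\le2\xi$, the Cauchy--Schwarz inequality gives $f^2+f'^2\le CA$. Thus $A\le CA/L$. For $L$ large this forces $\pmb v=0$, and then $\pmb u=0$.
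\end{proof}

\begin{proof}[Proof of Theorem \ref{t:roots}]
At $\gamma=\pi/2$ we have $K=0$, and $Z_s=N\Theta_0$ is increasing with range $(-N/4,N/4)$. The equations then have an explicit solution, for which $\dr=1$.

Suppose that a solution satisfies (i) at some point of the path. By Proposition \ref{p:inv} and the implicit function theorem, it extends analytically along either leg. The extension is ordered, and it is symmetric by local uniqueness. The quantities $\dr$ and $\min Z_c'$ vary continuously, because $Z_s$ and $Z_c'$ do so in the uniform norm. The hypotheses of Proposition \ref{p:boot} therefore hold nearby, and so does (i).

Along such a branch the roots stay bounded. They cannot collide in a limit, since the right-hand sides of \eqref{BE} are distinct. Property (i) also passes to limits. The branch thus extends over the whole path.
\end{proof}

\section{Proof of Theorem \ref{t:PF}}\label{s:PF}

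On the first leg, $\pmb\lambda$ solves the Bethe equations of the periodic XXZ chain
\[
-\sum_{j=1}^N\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}-\cos\gamma\,\sigma^z_j\sigma^z_{j+1}\big)
\]
with $M$ down spins \cite{YY66}. The corresponding Bethe vector $\phi_\gamma$, normalised so as to have a limit at $\gamma=0$, is analytic in $\gamma\in[0,\pi/2]$. At $\gamma=\pi/2$ it is a Slater determinant of consecutive momenta, hence proportional to $\prod_{\alpha<\beta}\sin(\pi(y_\beta-y_\alpha)/N)>0$. The Perron--Frobenius eigenvalue is simple, so $\phi_\gamma$ is a multiple of the Perron--Frobenius vector for $\gamma$ near $\pi/2$. By analyticity, this holds for all $\gamma$. The Gaudin--Korepin formula \cite{Kor82} states that $\|\phi_0\|^2$ is a non-zero multiple of the determinant of \eqref{gaudin}. Hence $\phi_0\ne0$, and its entries are strictly positive up to a common factor.

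Now consider \eqref{vec} at $t=0$. All the $x_j$ vanish, so the sum over $P'$ does not depend on $P$. It is a non-zero multiple of $(-1)^{\sum y_\alpha}\phi_0(y)$. Since $k_j=\frac{2\pi}L(j-\frac{N+1}2)$, we find the factorised form of \cite{OS90}:
\[
\psi(z,y)=\mathrm{const}\cdot\prod_{i<j}\sin\frac{\pi(z_j-z_i)}L\cdot(-1)^{\sum y_\alpha}\phi_0(y).
\]
Reordering the creation operators by spin removes the sign $(-1)^{\sum y_\alpha}$. In the Perron--Frobenius basis, and up to a common factor, $\psi$ at $t=0$ is therefore strictly positive on all configurations without a doubly occupied site, and zero on the others.

Let $\Psi_t$ be the normalised positive ground state of $\widetilde H$. Since $N\le L$, its energy stays bounded as $t\to0$ with $L$ fixed. Its weight on configurations with a doubly occupied site thus tends to $0$. Consequently $\langle\Psi_t,\psi\rangle\ne0$ for small $t>0$, and \eqref{eig} gives $\widetilde E(N,M)=-2\sum_j\cos k_j$ for these $t$. Both sides are analytic on $(0,t_0]$, so they agree there.\qed

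\section{Proof of Theorem \ref{t:energy}}\label{s:energy}

Write $[z]_r:=\max(-r,\min(z,r))$.

\subsection{Existence and convergence}

Along a subsequence, $Z_c/L$ and $Z_s/L$ converge locally uniformly, together with their derivatives, to odd functions $z_c$ and $z_s$. Put $\rho:=z_c'$ and $\sigma:=z_s'$. These functions are positive, by Theorem \ref{t:roots}(i) and the first inequality in \eqref{low}.

The centred counting function of the $k_j$ is within $\frac12$ of $[Z_c]_{N/2}$ on $[-\pi,\pi]$. Since $\dr\le1$, the function $F$ is within $\frac12$ of $[Z_s]_{M/2}$ on $\R$. No mass escapes to infinity: by \eqref{Zs} and \eqref{two}, at most $\tau(\lambda)+1\le CNe^{-\pi\lambda}+1$ roots exceed $\lambda\ge0$. It follows that, weakly,
\[
\frac1L\sum_{j\le N}\delta_{k_j}\to\rho\,1_{[-Q,Q]}dk,\qquad\frac1L\sum_\alpha\delta_{\lambda_\alpha}\to\sigma\,1_{[-B,B]}d\lambda,
\]
where $z_c(Q)=n/2$ and $z_s(B)=m/2$. Passing to the limit in the definitions of $Z_c'$ and $Z_s'$ gives \eqref{LW}. Theorem \ref{t:PF} and \eqref{twist} give the convergence of the energy along the subsequence. It remains to prove that the limit is unique.

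\subsection{Uniqueness}

Consider two even positive solutions of \eqref{LW}, and let $z_c,z_s$ and $\tilde z_c,\tilde z_s$ be the odd primitives of their densities. Set
\[
\delta:=[z_s]_{m/2}-[\tilde z_s]_{m/2},\qquad f:=\xi*\delta .
\]
Equation \eqref{LW} implies $\sigma(\lambda)=O(\lambda^{-2})$, so $\delta\in L^2(\R)$. Integrating the first equation gives $z_c(k)-\tilde z_c(k)=f(t\sin k)$. Truncation is monotone and $1$-Lipschitz. Hence
\[
[z_c(k)]_{n/2}-[\tilde z_c(k)]_{n/2}=\vartheta(k)f(t\sin k)\quad\text{with }0\le\vartheta\le1,
\qquad\text{and}\qquad\delta^2\le\delta\,(z_s-\tilde z_s).
\]
The first of these expressions vanishes at $k=\pm\pi$. The second equation and an integration by parts therefore yield
\[
z_s-\tilde z_s=\int_{-\pi}^\pi\xi(\cdot-t\sin k)\,t\cos k\,\vartheta(k)f(t\sin k)\,dk-K*\delta .
\]
Multiply by $\delta$ and integrate. Discarding the region where $\cos k<0$, we get
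\[
\int_\R\delta^2\le\int_{-\pi}^\pi t\cos k\,\vartheta(k)f(t\sin k)^2dk-\int_\R f^2\le\int_{-t}^tf^2-\int_\R f^2\le0 .
\]
Thus $\delta=0$. This determines successively $\rho$, $Q$, $\sigma$ and $B$.\qed

\medskip
Integrating the second equation of \eqref{LW} gives $\int_\R\sigma=n-m$. Hence $B=\infty$ if and only if $m=n/2$.

\section{Proof of Theorem \ref{t:metal}}\label{s:metal}

\subsection{The equations at zero magnetisation}

For $Q\in[0,\pi]$, introduce the operator $\cR$ and its transpose $\cR^*$ on $[-Q,Q]$:
\[
\cR\varphi(k):=t\cos k\int_{-Q}^QR(t\sin k-t\sin k')\varphi(k')dk',\qquad
\cR^*\varphi(k):=\int_{-Q}^QR(t\sin k-t\sin k')\,t\cos k'\varphi(k')dk'.
\]
The range of $\cR$ consists of functions $t\cos k\,f(t\sin k)$, and that of $\cR^*$ of functions $f(t\sin k)$. On such functions, each operator acts on $f$ by convolution with $R$ over $[-t\sin Q,t\sin Q]$. This convolution has norm at most $\frac12$. Thus $1-\cR$ and $1-\cR^*$ are invertible. The kernels are analytic, so the inverses depend analytically on $Q$.

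When $B=\infty$, eliminating $\sigma$ from \eqref{LW} by \eqref{conv} gives $\rho=\rho_Q:=(1-\cR)^{-1}\frac1{2\pi}$. For an even smooth periodic function $\varphi$, define its \emph{dressing} $\varphi^Q:=(1-\cR^*)^{-1}\varphi$. Then
\begin{equation}\label{dress}
\int_{-Q}^Q\varphi\rho_Q=\frac1{2\pi}\int_{-Q}^Q\varphi^Q,\qquad\frac d{dQ}\int_{-Q}^Q\varphi\rho_Q=2\rho_Q(Q)\varphi^Q(Q).
\end{equation}
The first identity is transposition. For the second, note that
\[
(1-\cR)\partial_Q\rho_Q=\rho_Q(Q)\,t\cos k\sum_\pm R(t\sin k\pm t\sin Q).
\]
It follows that $\int\varphi\,\partial_Q\rho_Q=2\rho_Q(Q)\,\cR^*\varphi^Q(Q)$, to which one adds the boundary term $2\rho_Q(Q)\varphi(Q)$.

Let $\zeta:=1^Q$, which takes values in $[1,2]$. Let $\kappa:=(-2\cos-\mu)^Q$, where $\mu=\mu(Q)$ is chosen so that $\kappa(Q)=0$. An integration by parts gives $\kappa'=(1-\cR)^{-1}(2\sin)$.

\begin{lemma}\label{l:pos}
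For every $Q\in(0,\pi]$, we have $\rho_Q>0$ on $[0,Q]$ and $\kappa'>0$ on $(0,Q]\setminus\{\pi\}$.
\end{lemma}

\begin{proof}
Fix $r\in\{0,1\}$, and write $y_Q:=(1-\cR)^{-1}\sin^r=\sin^rk+t\cos k\,f_Q(t\sin k)$. Then
\[
f_Q(x)=\int_{-Q}^QR(x-t\sin k)\sin^rk\,dk+\int_{-t\sin Q}^{t\sin Q}R(x-x')f_Q(x')dx'.
\]
On functions of parity $(-1)^r$, convolution with $R$ acts on $\R_+$ through the kernel $R(x-x')+(-1)^rR(x+x')$, which is non-negative. The Neumann series gives $f_Q\ge0$ on $\R_+$. This settles the case $k\le\pi/2$. For $Q>\pi/2$, observe that
\[
(f_\pi-f_Q)(x)=\int_{Q<|k|<\pi}R(x-t\sin k)y_\pi(k)dk+\int_{-t\sin Q}^{t\sin Q}R(x-x')(f_\pi-f_Q)(x')dx'.
\]
By Lemma \ref{l:half}, $y_\pi$ is positive on $(0,\pi)$, and also at $\pi$ if $r=0$. The same argument gives $f_\pi\ge f_Q$ on $\R_+$. Hence $y_Q\ge y_\pi$ on $[\pi/2,\pi]$.
\end{proof}

\subsection{Convexity and the Mott transition}

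By \eqref{dress}, $n(Q):=\int_{-Q}^Q\rho_Q$ has derivative $2\rho_Q(Q)\zeta(Q)>0$. It is therefore an analytic diffeomorphism from $[0,\pi]$ onto $[0,1]$. By Theorem \ref{t:energy}, $e(n(Q))=-2\int_{-Q}^Q\cos k\,\rho_Q$, so $e$ is analytic on $(0,1]$. Applying \eqref{dress} to $-2\cos-\mu$ gives $e'(n(Q))=\mu(Q)$.

Since $\kappa(\pm Q)=0$, the derivative of the function $\kappa$ with respect to $Q$ at fixed $\mu$ vanishes. Differentiating the relation $\kappa(Q)=0$ thus gives $\kappa'(Q)=\zeta(Q)\mu'(Q)$. Hence
\[
e''(n(Q))=\frac{\kappa'(Q)}{2\rho_Q(Q)\zeta(Q)^2},
\]
which is positive for $Q<\pi$ by Lemma \ref{l:pos}.

For every $Q$, the function $\kappa'$ is odd and periodic, so $\kappa'(\pi)=0$. At $Q=\pi$, Lemma \ref{l:half} gives $\kappa''(\pi)<0$. Therefore $e''(1)=0$ and $e'''(1)<0$, the derivatives being taken from the left. Finally, at $Q=\pi$,
\begin{equation}\label{kpi}
\kappa(k)=-2\cos k-\mu-2t\int_{-\pi}^\pi R(t\sin k-t\sin k')\cos^2k'\,dk'.
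\end{equation}
The condition $\kappa(\pi)=0$ and \eqref{mu} give $\mu(\pi)=\frac12(U-\Gamma(U))$. This proves the theorem.\qed

\medskip
With $Q$ determined by $n(Q)=n$, define
\begin{equation}\label{vel}
v_c:=\frac{\kappa'(Q)}{2\pi\rho_Q(Q)},\qquad v_s:=\frac{-\int_{-Q}^Qt\cos k\,\kappa(k)e^{\pi t\sin k}dk}{2\int_{-Q}^Q\rho_Q(k)e^{\pi t\sin k}dk}.
\end{equation}
Since $\kappa$ increases to $0$ on $[0,Q]$, pairing $k$ with $\pi-k$ shows that $v_s>0$. The values at $n=1$ follow from \eqref{kpi} and \eqref{rhopi}.

\section{Proof of Theorem \ref{t:cft}}\label{s:cft}

We start from an exact identity. Fix $Q\in[0,\pi]$ and an even smooth periodic function $\varphi$. Let $w_\varphi$ be the image of the measure $-t\cos k\,\varphi^Q(k)dk$ on $[-Q,Q]$ under $k\mapsto t\sin k$. Sum the relation $\varphi=\varphi^Q-\cR^*\varphi^Q$ over the roots, and use \eqref{Zc} to eliminate $R*\nu$. Together with \eqref{dress}, this gives
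\begin{equation}\label{exact}
\sum_{j\le N}\varphi(k_j)=L\int_{-Q}^Q\varphi\rho_Q+\Big(\sum_{j\le N}\varphi^Q(k_j)-\int_{-Q}^Q\varphi^QdZ_c\Big)+\int_\R(s*w_\varphi)\,d\eta .
\end{equation}
The middle term is covered by Lemma \ref{l:mid}. The last one is dominated by the extreme roots $\lambda_\alpha$, whose spacing is of order one. It can be computed without locating them.

\begin{lemma}\label{l:spin}
Let $N/L\to n>0$ with $S$ fixed. Let $w=w_L$ be even signed measures on $[-t,t]$ with bounded total variation. Put $a:=\frac1L\sum_{j\le N}e^{\pi x_j}$ and $b:=\int e^{\pi x}w(dx)$. Then
\[
\int_\R(s*w)\,d\eta=\frac{\pi b}{aL}\Big(\frac{S^2}2-\frac1{12}\Big)+o(1/L).
\]
\end{lemma}

\begin{proof}
We use three facts. First, $|\eta|\le S+1$. Second, $\eta^2$ is continuous, with $(\eta^2/2)'=\eta Z_s'$. Third, $\eta$ is a sawtooth function of $Z_s$ on $[\lambda_1,\lambda_M]$. By Theorem \ref{t:roots}(ii), this implies that $\eta\to0$ and $\eta^2\to\frac1{12}$ weakly-$*$ in $L^\infty(\R)$.

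Let $\chi(\lambda):=\tanh\pi\lambda$. Since $s(y)=e^{-\pi y}+O(e^{-3\pi y})$ as $y\to+\infty$, the function
\[
G:=(s*w)'+\frac{\pi b}{aL}\,\chi\cdot(s*\nu)
\]
and its derivatives are $O(e^{-3\pi|\lambda|})$. As $e^{-\pi\lambda_M}\asymp1/L$, an integration by parts gives
\[
\int_\R G\eta=-\int_{\lambda_1}^{\lambda_M}\Big(\frac G{Z_s'}\Big)'\Big(\frac{\eta^2}2-\frac1{24}\Big)+O(L^{-3}).
\]
The functions $L(G/Z_s')'$ are $O(e^{-2\pi|\lambda|})$ on $[\lambda_1,\lambda_M]$, and locally equicontinuous. The integral is therefore $o(1/L)$. Using $s*\nu=Z_s'-R'*\eta$, we deduce that
\[
\int(s*w)\,d\eta=-\int(s*w)'\eta=\frac{\pi b}{aL}\int\chi\,\eta\,\big(Z_s'-R'*\eta\big)+o(1/L).
\]
For the first term,
\[
\int\chi\,\eta Z_s'=S^2-\tfrac12\int\chi'\eta^2=S^2-\tfrac1{12}+o(1).
\]
For the second term, fix $L$ and consider $\int_{-A}^A\int_\R\chi(x)\eta(x)R'(x-y)\eta(y)\,dy\,dx$ as $A\to\infty$. Each of the regions $y>A$ and $y<-A$ contributes $S^2\int_0^\infty R=S^2/4$ in the limit. In the region $|y|\le A$ we symmetrise, using that $R'$ is odd. This gives
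\[
\int\chi\,\eta\,(R'*\eta)=\frac{S^2}2+\frac12\iint\big(\chi(x)-\chi(y)\big)R'(x-y)\eta(x)\eta(y)\,dx\,dy .
\]
The kernel is integrable on $\R^2$, because $\int|zR'(z)|dz<\infty$. The double integral thus tends to $0$ as $L\to\infty$, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cft}]
Take $Q=Q_L$ in \eqref{exact}, and put $n_L:=n(Q_L)$. For $\varphi=1$, Lemmata \ref{l:mid} and \ref{l:spin} give $N=Ln_L+O(1/L)$. For $\varphi=-2\cos-\mu$ with $\mu=\mu(Q_L)=e'(n_L)$, the same lemmata and Theorem \ref{t:PF} give
\[
\widetilde E-\mu N=L\big(e(n_L)-\mu n_L\big)-\frac{\kappa'(Q_L)}{12Z_c'(Q_L)}+\frac{\pi b}{aL}\Big(\frac{S^2}2-\frac1{12}\Big)+o(1/L).
\]
By Taylor's formula, $Le(n_L)+\mu(N-Ln_L)=Le(N/L)+O(L^{-3})$. By Section \ref{s:energy}, $Q_L\to Q$ with $n(Q)=n$. Also $Z_c'(Q_L)/L\to\rho_Q(Q)$ and $b/a\to2v_s$. The result follows.
\end{proof}

\section{Proof of Theorem \ref{t:gap}}

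Apply Theorem \ref{t:cft} with $(N,S)=(L,0)$ and with $(N,S)=(L-1,\frac12)$. By \eqref{twist} and Theorem \ref{t:metal},
\[
E(L-1)-E(L)=L\big(e(1-\tfrac1L)-e(1)\big)+O(1/L)=-\tfrac12(U-\Gamma(U))+O(1/L).
\]
Since $E(L+1)=E(L-1)+U$ by \eqref{sym}, the first claim follows.

For the second claim we follow Hastings and Koma \cite{HK06}. Their argument needs a gap only in the sectors $N=L\pm1$. We may assume that $L$ is large and that $\ell:=\mathrm{dist}(z,z')\ge1$. The operator $H':=H-E(L)-\frac U2(N-L)$ annihilates $\Psi$, and it is at least $\Gamma/4$ on both of these sectors. Let $c^*_{z,a}(u):=e^{iuH'}c^*_{z,a}e^{-iuH'}$. By the spectral theorem,
\[
\Phi(u):=\big\langle\Psi,\{c^*_{z,a}(u),c_{z',a}\}\Psi\big\rangle=\int e^{-iu\omega}\,\mathfrak m(d\omega),
\]
where the complex measure $\mathfrak m$ has total variation at most $2$ and is supported on $|\omega|\ge\Gamma/4$. Its total mass is $\Phi(0)=0$, and the correlation to be bounded equals $\mathfrak m(\R_+)=\frac12\int\sgn\omega\,\mathfrak m(d\omega)$. Now
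\[
\frac i\pi\,\mathrm{p.v.}\!\int e^{-iu\omega-u^2/\ell}\,\frac{du}u=\sgn\omega+O(e^{-\omega^2\ell/4}).
\]
The correlation is therefore at most $\int|\Phi(u)|e^{-u^2/\ell}|u|^{-1}du+Ce^{-\Gamma^2\ell/64}$. The Lieb--Robinson bound for fermions \cite{HK06} gives $|\Phi(u)|\le C(e^{v|u|}-1)e^{-\ell}$ for some $v=v(U)$. We use this bound for $|u|\le\ell/2v$, and $|\Phi|\le2$ elsewhere. The integral is then at most $Ce^{-c\ell}$.\qed

\section{Proof of Theorem \ref{t:attr}}\label{s:attr}

By \eqref{sym} and \eqref{twist}, the quantity of interest equals
\[
U+\widetilde E(L-2,p-1)-\widetilde E(L,p)+O(1/L),
\]
where the energies are those of the repulsive chain. The two sectors have the same $S=L/2-p$, and the same limiting densities $(n,m)=(1,d/2)$. Let $B<\infty$ be given by Theorem \ref{t:energy} for these densities. By Section \ref{s:energy}, in both sectors $Z_s'\asymp L$ on compact sets, and $Z_s^{-1}(M/2)\to B$. Write $B_0$ and $B_1$ for the values of $Z_s^{-1}(M/2)$ in the sectors $N=L$ and $N=L-2$.

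Apply \eqref{exact} with $Q=\pi$ and $\varphi=-2\cos-\mu$, where $\mu=\mu(\pi)$. The holes, if there are any, are at $\pi+O(1/L)$, and $\kappa(\pi)=0$. Lemma \ref{l:mid} over a period therefore gives
\begin{equation}\label{att1}
\widetilde E-\mu N=L(e(1)-\mu)+\int\varepsilon\,d\eta+O(1/L),\qquad\varepsilon:=s*w_\varphi .
\end{equation}
By \eqref{kpi}, $w_\varphi$ has density $4\sqrt{1-x^2/t^2}$ on $[-t,t]$. So $\varepsilon$ is even and strictly decreasing on $\R_+$.

We now dress the spin variable. For $\beta>0$ and a bounded smooth even function $f$, let $f_\beta$ be the bounded solution of $f_\beta=f+R*(f_\beta1_{|\lambda|>\beta})$. Using $(R*\eta)'=Z_s'-s*\nu$, we obtain
\begin{equation}\label{att2}
\int f\,d\eta=\Big(\int_{-\beta}^\beta f_\beta\,dZ_s-\sum_\alpha f_\beta(\lambda_\alpha)\Big)+\sum_{j\le N}\big(s*(f_\beta1_{|\lambda|>\beta})\big)(x_j).
\end{equation}
First take $f=1$ and $\beta=B_i$. By Lemma \ref{l:mid} and \eqref{period},
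\[
2S=L\int_{|\lambda|>B_i}f_{B_i}\sigma_0+O(1),\qquad\sigma_0(\lambda):=\frac1{2\pi}\int_{-\pi}^\pi s(\lambda-t\sin k)dk .
\]
For this choice of $f$, the function $f_\beta$ is at least $1$ and decreases with $\beta$. The integral thus has derivative at most $-2\sigma_0(\beta)<0$ in $\beta$. Hence $B_1-B_0=O(1/L)$.

Next take $f=h/2-\varepsilon$, with $h$ chosen so that $\epsilon_\beta:=f_\beta$ vanishes at $\pm\beta$. Then $\epsilon_\beta'=-\varepsilon'+R*(\epsilon_\beta'1_{|\lambda|>\beta})$. The Neumann series for odd functions, as in Lemma \ref{l:pos}, gives $\epsilon_\beta'>0$ on $(0,\infty)$. So $\epsilon_\beta>0$ outside $[-\beta,\beta]$.

Use $\beta=B_0$ in both sectors. The bracket in \eqref{att2} is $O(1/L)$, by Lemma \ref{l:mid} and because $\epsilon_{B_0}=O(1/L)$ between $B_0$ and $B_1$. Put $G:=s*(\epsilon_{B_0}1_{|\lambda|>B_0})$. Adding and subtracting the holes in the last sum of \eqref{att2}, we find
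\[
\int\varepsilon\,d\eta=hS-\frac L{2\pi}\int_{-\pi}^\pi G(t\sin k)dk+(L-N)G(0)+O(1/L).
\]
Insert this in \eqref{att1}, subtract the two sectors, and recall that $U-2\mu=\Gamma(U)$. The spin gap converges to
\begin{equation}\label{spingap}
\Gamma(U)+2\int_{|\lambda|>B}s(\lambda)\epsilon_B(\lambda)\,d\lambda>\Gamma(U).
\end{equation}
This proves the theorem.\qed

\appendix
\section{The kernels and their Fourier transforms}\label{A}

We use $\widehat f(\omega)=\int e^{-i\omega x}f(x)dx$. Set
\[
s(x):=\frac1{2\cosh\pi x},\qquad\Theta_0(x):=\int_0^xs,\qquad\widehat R:=\frac{\widehat K}{1+\widehat K}.
\]
Then $\widehat s=1/(2\cosh\frac\omega2)$ and $\Theta_0(\infty)=\frac14$. For $x\ge0$, the concavity of the sine gives
\begin{equation}\label{sq}
s(x)=\tfrac12\sin\big(2\pi(\tfrac14-\Theta_0(x))\big)\ge2\big(\tfrac14-\Theta_0(x)\big).
\end{equation}

\subsection{Case $\gamma=0$}
Here $\widehat\xi=e^{-|\omega|/2}$, $\widehat K=e^{-|\omega|}$ and $\widehat R=1/(1+e^{|\omega|})$. Consequently
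\begin{equation}\label{conv}
K=\xi*\xi,\qquad R=s*\xi,\qquad s=\xi-R*\xi,\qquad\Theta_1=\Theta_0+K*\Theta_0 .
\end{equation}
A convolution of even unimodal functions is even and unimodal. So $R$ is positive, even and decreasing on $\R_+$. Its mass is $\frac12$, and $R(0)=\frac{\log2}\pi<0.221$.

\subsection{Case $0<\gamma\le\pi/2$}
This case occurs only on the first leg. We set
\[
\Theta_1(x):=\tfrac1\pi\arctan\big(\tanh(\gamma x)\cot\tfrac\gamma2\big),\qquad\Theta_2(x):=\tfrac1\pi\arctan\big(\tanh(\gamma x)\cot\gamma\big),\qquad K:=\Theta_2'.
\]
These functions are analytic in $\gamma$, and they reduce to the previous ones at $\gamma=0$. The following formulae are rescalings of those in \cite[Appendices A and B]{DKKMT}. One has $\Theta_1=\Theta_0+K*\Theta_0$ and
\[
0\le\widehat K(\omega)=\frac{\sinh((\pi-2\gamma)\omega/2\gamma)}{\sinh(\pi\omega/2\gamma)}\le e^{-|\omega|}.
\]
Moreover, $R$ is the convolution of $s$ with a non-negative multiple of $\big(\cosh\frac{2\pi\gamma x}{\pi-\gamma}-\cos\frac{\pi\gamma}{\pi-\gamma}\big)^{-1}$. Hence $R$ is again non-negative, even and non-increasing on $\R_+$. Its mass is at most $\frac12$, and $R(0)\le\frac{\log2}\pi$.

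\section{Computations at half filling}\label{B}

For $Q=\pi$ we have $\cR^2=0$. Thus, for $r\in\{0,1\}$,
\begin{equation}\label{rhopi}
y_r(k):=\sin^rk+t\cos k\int_{-\pi}^\pi R(t\sin k-t\sin k')\sin^rk'\,dk'
\end{equation}
gives $\rho_\pi=y_0/2\pi$ and $\kappa'=2y_1$. The positivity of $\rho_\pi$ is also proved in \cite{LW03}.

\begin{lemma}\label{l:half}
We have $y_0>0$ on $\R$, $y_1>0$ on $(0,\pi)$, and $y_1'(\pi)<0$. Moreover, for $t>0$,
\begin{equation}\label{mu}
2-2t\int_{-\pi}^\pi R(t\sin k)\cos^2k\,dk=\tfrac12\big(U-\Gamma(U)\big).
\end{equation}
\end{lemma}

\begin{proof}
The claims on $y_r$ are clear when $t=0$. For $k\in[0,\pi/2]$, they follow from $R(x-x')\pm R(x+x')\ge0$ for $x,x'\ge0$.

Let $R_t:=tR(t\,\cdot)$, so that $1-2\widehat{R_t}=\sgn\omega\,\tanh(\omega/2t)$. The Hilbert transform $\mathcal Hw(z):=\frac1\pi\,\mathrm{p.v.}\int\frac{w(y)}{z-y}dy$ has multiplier $-i\sgn\omega$. Convolution with $t/\sinh(\pi tx)$ has multiplier $-i\tanh(\omega/2t)$. Therefore
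\begin{equation}\label{hil}
(w-2R_t*w)(x)=t\,\mathrm{p.v.}\!\int\frac{\mathcal Hw(z)}{\sinh\pi t(z-x)}\,dz .
\end{equation}
First take $w(x)=x^r(1-x^2)^{-1/2}1_{|x|<1}$. Then $\mathcal Hw(z)=\sgn(z)z^r(z^2-1)^{-1/2}1_{|z|>1}-r$, and the constant does not contribute to \eqref{hil}. For $\cos k<0$ and $x=\sin k$, we have $y_r(k)=|\cos k|\,(w-2R_t*w)(x)$. This gives
\[
y_r(k)=t|\cos k|\int_1^\infty\Big(\frac1{\sinh\pi t(z-x)}+\frac{(-1)^r}{\sinh\pi t(z+x)}\Big)\frac{z^r\,dz}{\sqrt{z^2-1}} .
\]
The three claims on $y_r$ follow, since $1/\sinh$ is positive on $(0,\infty)$ and has negative derivative there.

Next take $w(x)=\sqrt{1-x^2}\,1_{|x|<1}$, for which $\mathcal Hw(z)=z-\sgn(z)\sqrt{z^2-1}\,1_{|z|>1}$. The left-hand side of \eqref{mu} is $2(w-2R_t*w)(0)$. By \eqref{hil}, it equals
\[
\frac1t-4t\int_1^\infty\frac{\sqrt{z^2-1}}{\sinh\pi tz}\,dz=\tfrac12\big(U-\Gamma(U)\big).\qedhere
\]
\end{proof}

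\end{document}
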